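\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\PP{\mathbb P}
\def\ep{\varepsilon}
\def\LL{\mathcal L}\def\BB{\mathcal B}\def\Ab{\mathcal A}
\def\II{\mathcal I}\def\KK{\mathcal K}\def\NN{\mathcal N}
\def\re{\operatorname{Re}}\def\Tr{\operatorname{Tr}}
\def\dist{\operatorname{dist}}\def\av{\operatorname{av}}
\def\dG{\mathrm d\Gamma}
\def\la{\langle}\def\ra{\rangle}
\begin{document}
\title[Zero-point energy of the vortex lattice]{The zero-point energy of the vortex lattice in a fast rotating Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study $N$ bosons with contact interaction in the lowest Landau level, confined by a harmonic trap which may be asymmetric. The filling factor is large, but the number of vortices may be arbitrarily larger, so that the thermodynamic limit is included. We prove that the ground state energy is the Gross-Pitaevskii energy plus the explicit correction predicted by Bogoliubov theory, which comes from the zero-point motion of the Tkachenko modes. This is the analogue of the Lee-Huang-Yang formula for a vortex lattice, and it gives the first two terms of the yrast line. We also prove that the many-body ground state is locally a hexagonal Abrikosov lattice, and we compute its structure factor. The proof does not use Bose-Einstein condensation.
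\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
When a trapped Bose gas rotates almost as fast as the trap allows, its atoms occupy the lowest Landau level. Its state then depends on the filling factor, that is, the number of atoms per vortex. At large filling the vortices form a hexagonal lattice. When the filling decreases, the zero-point motion of this lattice grows, and it is expected to melt into a quantum Hall liquid. We refer to N.R.~Cooper \cite{Co} for the physics and to M.~Lewin and R.~Seiringer \cite{LS} for the derivation of the model.

The mathematical theory of the lattice has been developed in the Gross-Pitaevskii approximation, which ignores this motion. A.~Aftalion, X.~Blanc and F.~Nier \cite{ABN} obtained an upper bound for the energy from a hexagonal test function. A.~Aftalion, X.~Blanc and N.~Lerner \cite{ABL} extended it to asymmetric traps and left the matching lower bound open. D.-T.~Nguyen and N.~Rougerie \cite{NR} reduced this question, for radial traps, to the homogeneous Abrikosov problem. That problem was recently solved by G.~Di~Fratta and V.~Slastikov \cite{DS} and by Q.~Cheng \cite{Ch}, using the Gaussian minorants constructed in \cite{OA}. For the many-body problem, E.H.~Lieb, R.~Seiringer and J.~Yngvason \cite{LSY} proved that the Gross-Pitaevskii energy is correct to leading order at large filling.

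Our aim is the next order, where the quantum nature of the lattice first appears. Bogoliubov's approximation was worked out for the vortex lattice by J.~Sinova, C.B.~Hanna and A.H.~MacDonald \cite{SHM} and by S.I.~Matveenko and G.V.~Shlyapnikov \cite{MS}. The underlying linear problem is studied in \cite{Ni,GST}. The approximation has been justified for mean-field systems in a fixed trap \cite{Se,LNSS}, and, in the thermodynamic limit, for the energy of the dilute gas at rest \cite{YY,FS}. These proofs expand around a condensate, either globally or in boxes. Here the candidate condensates form a family of crystals, the excitations have no gap, and no global condensation is expected in the thermodynamic limit \cite{SHM}. To our knowledge, the second term of the energy had not been established for a large vortex lattice.

\subsection{The many-body problem}
Let $\mathscr E$ be the space of functions $F(z)e^{-\pi|z|^2/2}$, with $F$ entire and $z=x_1+ix_2$, under locally uniform convergence. Let $\Lambda_0=\mathscr E\cap L^2(\R^2)$. With $[y,x]=y_1x_2-y_2x_1$, the orthogonal projection on $\Lambda_0$ has the kernel
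$$\Pi_0(x,y)=e^{-\frac\pi2|x-y|^2+i\pi[y,x]}.$$
The symplectic reduction of \cite{ABL} brings the Gross-Pitaevskii problem in the lowest Landau level of an asymmetric trap to the form
\begin{equation}\label{GP}
I(\ep,\kappa)=\inf\Bigl\{\int\tfrac12(\ep^2x_1^2+\kappa^2x_2^2)|u|^2+\tfrac{g_0}2|u|^4,\quad u\in\Lambda_0,\ \|u\|_{L^2}=1\Bigr\},
\end{equation}
where $0<\ep\le\kappa$ and $g_0>0$ is fixed. The corresponding many-body Hamiltonian is the operator on $\otimes_s^N\Lambda_0$ defined by the quadratic form of
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N\tfrac12\bigl(\ep^2x_{j,1}^2+\kappa^2x_{j,2}^2\bigr)+\frac{g_0}N\,\II,\qquad \II=\sum_{i<j}\delta(x_i-x_j).
\end{equation}
We denote by $E_N$ the bottom of its spectrum.

Let $\LL$ be a hexagonal lattice of covolume $1$, let $\BB$ be its Voronoi cell, and let $r_0=(2/\sqrt3)^{1/2}$ be its minimal distance. We set
$$G(k)=e^{-\pi|k|^2},\qquad b=\sum_{a\in\LL}G(a)=1.15959\dots,\qquad D=\{|k|<r_0\}.$$
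The Thomas-Fermi density is the inverted parabola $n=(n_0)_+$, where
\begin{equation}\label{TF}
n_0=\nu\Bigl(1-\frac{x_1^2}{R_1^2}-\frac{x_2^2}{R_2^2}\Bigr),\quad
R_1^4=\frac{4bg_0\kappa}{\pi\ep^3},\quad R_2^4=\frac{4bg_0\ep}{\pi\kappa^3},\quad \nu=\frac{2N}{\pi R_1R_2}.
\end{equation}
There is one vortex per unit area, so $\nu$ is the filling factor at the centre. (The letters $\nu$ and $\omega$ do not have the meaning they have in \cite{ABL}.) All limits are taken in the regime
\begin{equation}\label{regime}
N^2\ep\kappa\to\infty,\quad N\kappa^2\to0,\qquad\text{that is,}\qquad 1\ll\nu\ll R_2^2.
\end{equation}
Such values of $N$ exist exactly when $\kappa\ll\ep^{1/3}$, which is the weakly anisotropic case of \cite{ABL}. No upper bound on $R_2$ is imposed in terms of $\nu$. Our results therefore apply if one first lets $R_2\to\infty$ at fixed filling, and then $\nu\to\infty$.

\subsection{The Abrikosov lattice and its vibrations}
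Let $\Ab$ be the set of $v\in\mathscr E$ such that $|v|$ is periodic under a rotated copy of $\LL$ and $\av|v|^2=1$, where $\av$ is the mean over a cell. These are the hexagonal Theta functions of \cite{ABN,ABL}, up to symmetries and normalization. Bogoliubov theory predicts that their vibrations, the Tkachenko modes, have frequencies proportional to
\begin{gather}
\omega(k)=\sqrt{A(k)^2-|B(k)|^2},\label{omega}\\
A(k)=2\sum_{a\in\LL}G(k+a)-b,\qquad B(k)=\sum_{a\in\LL}G(k+a)e^{2i\pi[k,a]}.\notag
\end{gather}
We shall see that $A\ge|B|$ and $\int_\BB A=2-b$. The predicted correction to the energy is given by the constant
\begin{equation}\label{cstar}
c_*=\frac12\int_\BB\bigl(A(k)-\omega(k)\bigr)\,dk.
\end{equation}
The appendix shows that $0.23<c_*<0.43$. A numerical quadrature gives $c_*\approx0.25$.

\subsection{Main results}
\subsubsection{The energy}
\begin{theorem}\label{th1}
In the regime \eqref{regime} we have\footnote{The constant displayed in \cite[Theorem 1.1]{ABL} has an additional factor $\sqrt2$, which appears to be a misprint.}
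\begin{equation}\label{main}
E_N=N\,I(\ep,\kappa)-c_*g_0+o(1)=\frac23N\sqrt{\frac{bg_0\ep\kappa}\pi}-c_*g_0+o(1).
\end{equation}
\end{theorem}
The correction has relative size $1/\nu$ and does not depend on the trap. In the language of the local density approximation, \eqref{main} says that the gas at filling $\nu$ and unit coupling has the energy $\frac b2\nu^2-c_*\nu+o(\nu)$ per unit area.

The result can also be stated without a trap. The yrast energy $\Upsilon_N(L)$ is the lowest eigenvalue of $\II$ on the $N$-particle states of angular momentum $L$, namely those whose entire factor is a homogeneous polynomial of degree $L$.
\begin{theorem}\label{th2}
If $N^{3/2}\ll L\ll N^2$, then
$$\Upsilon_N(L)=\frac{2b}9\,\frac{N^3}L-c_*N+o(N).$$
\end{theorem}

\subsubsection{The ground state}
Let $(h_j)$ be an orthonormal basis of $\Lambda_0$. Let $\mathfrak m$ be the law on $\mathscr E$ of $u=\sum\zeta_jh_j$, where the $\zeta_j$ are independent standard complex Gaussian variables. A vector $\Psi\in\otimes_s^N\Lambda_0$ is identified isometrically with
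$$\Psi(u)=\la u^{\otimes N},\Psi\ra/\sqrt{N!}\in L^2(\mathfrak m).$$
Its \emph{Husimi measure} $|\Psi(u)|^2\,d\mathfrak m$ is the law of the result of a measurement of the field in coherent states. We also define the magnetic translations and the (guiding centre) structure factor by
$$T_au(x)=e^{i\pi[a,x]}u(x-a),\qquad\rho_k=\sum_jT_k^{(j)},\qquad S_\Psi(k)=\frac1N\|\rho_k\Psi\|^2.$$

\begin{theorem}\label{th3}
Assume \eqref{regime}. Let $\Psi=\Psi_N$ be normalized states with $\la\Psi,H_N\Psi\ra=E_N+o(1)$.
\begin{enumerate}
\item[(i)] Draw $u$ from the Husimi measure of $\Psi$ and, independently, a point $y$ with density $n/N$. Then, for every $\ell>0$,
$$\inf_{v\in\Ab}\ \sup_{|x|\le\ell}\bigl|n(y)^{-1/2}T_{-y}u(x)-v(x)\bigr|\longrightarrow0\quad\text{in probability.}$$
\item[(ii)] For every continuous radial function $\phi$ with compact support in $D\setminus\{0\}$,
$$\int\phi\,S_\Psi\longrightarrow\int\phi(k)\,\frac{A(k)-\re B(k)}{\omega(k)}\,dk.$$
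\end{enumerate}
\end{theorem}
Thus the quantum ground state is locally a hexagonal crystal. Inside the first Bragg ring, its density fluctuations are those of the vacuum of the Tkachenko modes.

Let us describe the proof. A Gaussian minorant turns the Hamiltonian into a sum of squares of one-body operators, plus explicit terms. This step uses the self-duality of the structure factor, noticed by F.D.M.~Haldane \cite{Ha} and exploited for numerical lower bounds in \cite{Gao}; its classical version is the argument of \cite{DS,Ch}. The squares vanish on classical Abrikosov lattices, but they cannot all vanish on a quantum state, because the operators do not commute. Their commutators are large, of order $\nu$, and can be evaluated on the classical field. The uncertainty principle then gives a lower bound, and this bound turns out to be exactly the zero-point energy.

This last step is modelled on the inequalities of A.~Melin \cite{Me} and R.~Montgomery \cite{Mo}. It needs no decomposition into boxes, and only qualitative information on the classical field. We obtain that information by averaging over the blow-up centre, as in \cite{SS}, and by classifying the stationary limits. The corresponding classification on a finite torus is due to Cheng \cite{Ch}. Our argument in the plane is different.

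All three theorems rest on Theorem \ref{cert} below. It is a computer-assisted result from recent preprints, which we quote and do not reprove.

Section 2 contains the sum of squares and Section 3 the facts we need on Abrikosov lattices. The lower and upper bounds occupy Sections 4 and 5, and Section 6 concludes.

\subsubsection*{Open questions}
Theorem \ref{th3} gives crystalline order on every fixed length scale as $\nu\to\infty$. It does not give long-range order at a fixed filling. We have no rate for the remainder in \eqref{main}. We expect the first equality in \eqref{main} to hold also for $N\gtrsim\kappa^{-2}$, provided $\kappa\ll\ep^{1/3}$, but our bounds on the gradient corrections to $I(\ep,\kappa)$ are too weak there.

\section{The energy as a sum of squares}
\subsection{Magnetic translations}
Scalar products are antilinear on the left. We write
$$e_k(x)=e^{2i\pi[k,x]},\qquad \hat f(k)=\int fe_{-k},\qquad f^y=f(\cdot-y).$$
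This Fourier transform is an involution, it agrees with the usual one on radial functions, and $\LL$ is its own dual lattice. A Gaussian integration gives
\begin{equation}\label{weyl}
T_aT_{a'}=e^{i\pi[a,a']}T_{a+a'},\qquad\Pi_0e_k\Pi_0=G(k)^{1/2}T_k.
\end{equation}
These formulas, and the identity $\Pi_0u=u$, extend to tempered elements of $\mathscr E$ (see \cite[Section 4.1]{ABL}). We set $M_f=\Pi_0f\Pi_0$, $\dG(M)=\sum_jM^{(j)}$ and $X(f)=\dG(M_f)$. For $f\in\mathscr S(\R^2)$, the operator $M_f$ is of trace class and $\Tr M_f=\int f$. By \eqref{weyl} and Plancherel's formula,
\begin{equation}\label{planch}
\int\|X(f^y)\Psi\|^2dy=\int|\hat f(k)|^2G(k)\,\|\rho_k\Psi\|^2dk.
\end{equation}

\begin{lem}\label{exch}
If $\phi\in\mathscr S(\R^2)$ is even, the operators $\int\phi(k)\,T_k\otimes T_{-k}\,dk$ and $\int\hat\phi(k)\,T_k\otimes T_{-k}\,dk$ coincide on symmetric tensors.
\end{lem}
\begin{proof}
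Let $F(k)=\la u_1,T_kv_1\ra\la u_2,T_{-k}v_2\ra$. Moyal's identity reads $\int F=\la u_1,v_2\ra\la u_2,v_1\ra$. Since $e_{-a}(k)T_k=T_{-a}T_kT_a$, it implies $\hat F(a)=\la u_1,T_{-a}v_2\ra\la u_2,T_av_1\ra$. By Parseval's formula, the first operator is the second one composed with the exchange of the two factors.
\end{proof}

\subsection{The Gaussian minorants}
The following statement was conjectured by H.~Cohn and A.~Kumar \cite{CK} and proved in \cite{OA}. We use the form given by M.~Faulhuber and P.~Petersen \cite[Proposition 4.1 and Lemma 4.2]{FP}, who added the strict inequality.
\begin{theorem}[\cite{OA,FP}]\label{cert}
For every $t>0$ there is a real radial function $F_t\in\mathscr S(\R^2)$ such that $F_t\le G^t$ and $\hat F_t\ge0$, with equality in both on $\LL\setminus\{0\}$, and
$$\hat F_t(0)-F_t(0)=\sum_{a\in\LL\setminus\{0\}}G(a)^t.$$
Moreover $F_t<G^t$ on $D\setminus\{0\}$.
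\end{theorem}
We set $W=G-F_1+\hat F_1$. This radial Schwartz function is nonnegative, positive on $D$, and zero on $\LL\setminus\{0\}$. It satisfies
\begin{equation}\label{W}
W+\hat W=2G,\qquad W(0)=b,\qquad\int W=2-b.
\end{equation}
For a radial integrable function $U\ge0$, we define
\begin{gather}
A_U(q)=\sum_{a\in\LL}U(q+a),\qquad B_U(q)=\sum_{a\in\LL}U(q+a)e^{2i\pi[q,a]},\notag\\
\omega_U^2=A_U^2-|B_U|^2=\sum_{a,a'\in\LL}U(q+a)U(q+a')\bigl(1-\cos2\pi[q,a-a']\bigr),\qquad Z[U]=\int_\BB\omega_U.\label{Z}
\end{gather}
The function $\omega_U$ is nondecreasing and homogeneous of degree one in $U$. Poisson's formula gives $A_{\hat W}(q)=\sum_aW(a)e^{2i\pi[a,q]}=b$ and $B_{\hat W}=B_W$. With \eqref{W}, this yields
\begin{equation}\label{ZW}
A_W=A,\qquad B_W=B,\qquad c_*=\tfrac12\bigl(2-b-Z[W]\bigr).
\end{equation}
In particular $A\ge|B|$, and $Z[W]$ does not depend on the choice of the minorant.

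\subsection{Decomposition of the Hamiltonian}
From now on we divide $H_N$ by $g_0/N$. By \eqref{TF}, we obtain $H=\dG(M_V)+\II$ with $V=b(\nu-n_0)\ge0$. We let $\Omega=\{n>0\}$, and note that
$$\int n=N,\qquad\int n^2=\tfrac23\nu N,\qquad|\Omega|=2N/\nu.$$
On the Fock space over $\Lambda_0$, with number operator $\NN$, we introduce
$$\KK=H-b\nu\NN+\frac b2\int n^2=\II-bX(n_0)+\frac b2\int n^2.$$
On $N$-particle states, $\KK=H-\frac23b\nu N$. The second expression for $E_N$ in \eqref{main} is therefore equivalent to
\begin{equation}\label{goal}
\inf\operatorname{spec}\KK|_{\NN=N}=-c_*N+o(N).
\end{equation}

Fix a radial probability density $\chi_1\in\mathscr S(\R^2)$ with $\hat\chi_1$ supported in the unit disc, and set
$$\chi=s^{-2}\chi_1(\cdot/s),\qquad W_s=W-bG\hat\chi^2.$$
We have $\hat\chi^2\le1-cs^2|k|^2$ for $|k|\le1/s$, while $W\ge bG(1-C|k|^2)$ near $0$. Hence, for $s$ large, $0\le W_s\le W$ and $W_s>0$ on $D\setminus\{0\}$. Also $W_s=W$ for $|k|\ge1/s$. The parameter $s$ is fixed until Section 6.

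\begin{pro}\label{sos}
For all values of the parameters, and every normalized state $\Psi$ with $N'$ particles,
\begin{equation}\label{SOS}
\la\Psi,\KK\Psi\ra\ge\frac12\int W_s\|\rho_k\Psi\|^2dk+\frac b2\int\bigl\|(X(\chi^y)-n(y))\Psi\bigr\|^2dy-\Bigl(\frac{2-b}2+\frac{C_s\nu}{R_2^2}\Bigr)N'.
\end{equation}
In particular $\KK\ge-\NN$ eventually in the regime \eqref{regime}.
\end{pro}
\begin{proof}
By \eqref{weyl}, the projection of $\delta(x-x')=\int e_k(x)e_{-k}(x')dk$ is $\int G(k)\,T_k\otimes T_{-k}\,dk$. Lemma \ref{exch} and \eqref{W} allow us to replace $G$ by $W$. Using \eqref{planch}, we get
$$2\II=\int W\rho_k^*\rho_k\,dk-(2-b)N'=\int W_s\rho_k^*\rho_k\,dk+b\int X(\chi^y)^2dy-(2-b)N'.$$
Completing the square gives \eqref{SOS} as an equality, with $bX(\chi*n-n_0)$ in place of $-C_s\nu N'/R_2^2$. Since $\chi$ is nonnegative and even, $\chi*n\ge\chi*n_0\ge n_0-C_s\nu/R_2^2$.
\end{proof}

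\section{Abrikosov lattices}
\subsection{Bloch decomposition}
Let $v\in\Ab$. After a rotation, its lattice is $\LL$. For $a\in\LL$, the meromorphic function $T_av/v$ has modulus one, so that $T_av=\vartheta_av$ with $|\vartheta_a|=1$ and $\vartheta_{-a}=\bar\vartheta_a$. We set $v_q=T_qv$. The function $\bar vv_qe_{-q}$ is periodic. Its Fourier coefficients follow from \eqref{weyl} and from $v_{q+a}=e^{-i\pi[q,a]}\vartheta_av_q$:
\begin{equation}\label{bloch}
\bar v\,v_q=\sum_{a\in\LL}G(q+a)^{1/2}\,\bar\vartheta_a\,e^{i\pi[q,a]}\,e_{q+a}.
\end{equation}
Parseval's formula, and \eqref{weyl} once more, give
\begin{equation}\label{AB}
\av|v|^4=b,\quad\Pi_0(|v|^2v)=bv,\quad\av\bigl((2|v|^2-b)|v_q|^2\bigr)=A(q),\quad\av\bigl(\bar v^2v_qv_{-q}\bigr)=B(q).
\end{equation}
We also recall that $\phi\mapsto\int_\BB\phi(q)v_q\,dq$ is an isometry from $L^2(\BB)$ into $\Lambda_0$ (the Zak transform). This is Parseval's formula on $\BB$, applied cell by cell.

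Let $w\in C_c^\infty(\R^2)$ be real and radial, and define $f$ by $\hat f=wG^{-1/2}$. Let $D_\ell$ be the disc of radius $\ell$ centred at $0$, let $(\theta_i)$ be a real orthonormal basis of $L^2(D_\ell)$, and put $f_i=f*\theta_i$. For tempered $v\in\mathscr E$ we define the $m\times m$ matrix
\begin{equation}\label{Cij}
C_{ij}(v)=\la v,[M_{f_i},M_{f_j}]v\ra=\iint\bigl(f_i(x)f_j(x')-f_j(x)f_i(x')\bigr)\overline{v(x)}\,\Pi_0(x,x')\,v(x')\,dx\,dx'.
\end{equation}
It is Hermitian and antisymmetric.

\begin{lem}\label{trace}
For $v\in\Ab$, we have $\displaystyle\liminf_{\ell\to\infty}\liminf_{m\to\infty}|D_\ell|^{-1}\Tr|C(v)|\ge2Z[w^2]$.
\end{lem}
\begin{proof}
The matrix $C(v)$ is the compression, to the span of $\theta_1,\dots,\theta_m$, of the operator $\mathcal C$ on $L^2(\R^2)$ with kernel $\la v,[M_{f^x},M_{f^{x'}}]v\ra$. This operator is self-adjoint and commutes with lattice translations. Its kernel is bounded and decays rapidly away from the diagonal. By \eqref{weyl},
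$$\mathcal Ce_k=w(k)\,f*\bigl(\bar v\,v_k-\overline{v_{-k}}\,v\bigr).$$
Hence, by \eqref{bloch}, the Bloch fibre of $\mathcal C$ at $q\in\BB$, in the basis $(e_{q+a})_{a\in\LL}$, is
$$\mathcal C_q=|z^+\ra\la z^+|-|z^-\ra\la z^-|,\qquad z^\pm(a)=w(q+a)\,\bar\vartheta_a\,e^{\pm i\pi[q,a]}.$$
Since $\|z^\pm\|^2=A_{w^2}(q)$ and $\la z^-,z^+\ra=B_{w^2}(q)$, the only possibly nonzero eigenvalues of $\mathcal C_q$ are $\pm\omega_{w^2}(q)$.

Let $P$ be an odd polynomial with $|P|\le1$ on the spectrum of $\mathcal C$. Testing $C(v)$ against the compression of $P(\mathcal C)$, we find
$$\liminf_{m\to\infty}\Tr|C(v)|\ge\iint_{D_\ell\times D_\ell}P(\mathcal C)(x,x')\,\mathcal C(x',x)\,dx\,dx'.$$
After division by $|D_\ell|$, the right-hand side tends to the trace per unit area of $P(\mathcal C)\mathcal C$, which is $2\int_\BB\omega_{w^2}P(\omega_{w^2})$. We conclude by letting $P$ approach the sign function.
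\end{proof}

\subsection{Rigidity}
We call a probability measure on $\mathscr E$ \emph{stationary} if it is invariant under all the maps $e^{i\theta}T_a$.
\begin{pro}\label{rigid}
Let $\PP$ be stationary. Assume that, almost surely, $|u|^2$ is tempered and its Fourier transform equals $\delta_0$ in $D$. Then $\PP(\Ab)=1$.
\end{pro}
\begin{proof}
We have $\chi*|u|^2=1$, so the mean value inequality gives $|u|\le C$. Thus $\PP$ is carried by a compact invariant set, and by ergodic decomposition we may assume that it is ergodic.

For $j=0,1$, let $\mathcal H_j$ be the space of $\xi\in L^2(\PP)$ such that $\xi(e^{i\theta}u)=e^{ij\theta}\xi(u)$. We put $\tau_x\xi=\xi\circ T_{-x}$ and call $\xi_u(x)=(\tau_x\xi)(u)$ the field of $\xi$. It is almost surely tempered.

On $\mathcal H_0$, the $\tau_x$ form a unitary group, and we write $\tau_x=\int e_k(x)\Sigma(dk)$. By ergodicity, $\Sigma(\{0\})$ is the projection on constants. On $\mathcal H_1$, the operator $\mathsf P=\int G(a)^{1/2}\tau_a\,da$ is self-adjoint, and the field of $\mathsf P\xi$ is $\Pi_0\xi_u$. So $\mathsf P$ is an orthogonal projection. Its range $\mathcal V$ contains the unit vector $\xi_0(u)=u(0)$.

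\smallskip\noindent\emph{Step 1: spectral measures.}
For $\xi\in\mathcal V$, let $\Xi_a=\overline{u(a)}\,\xi\in\mathcal H_0$, and define
$$\sigma_\xi(dk)=G(k)^{-1}\|\Sigma(dk)\Xi_0\|^2.$$
The field of $\Xi_a$ is $e_{-a}\overline{T_{-a}u}\,\xi_u$. For $h,h'\in\Lambda_0$, \eqref{weyl} shows that the Fourier transform of $e_{-a}\overline{T_{-a}h}\,h'$ is $G(k+a)^{1/2}e^{i\pi[k,a]}\la T_kh,h'\ra$. It is thus the transform of $\bar hh'$ multiplied by
$$m_a(k)=G(k+a)^{1/2}G(k)^{-1/2}e^{i\pi[k,a]}.$$
This relation extends to tempered $h,h'$, by approximating $h$ with $\Pi_0(1_{D_\ell}h)$ and likewise $h'$. Hence $\Sigma(F)\Xi_a=m_a(\Sigma)\Sigma(F)\Xi_0$ for bounded Borel sets $F$, and
\begin{equation}\label{key}
\int G(k+a)\,\sigma_\xi(dk)=\E\bigl(|u(a)|^2|\xi|^2\bigr).
\end{equation}
In particular $\sigma_\xi$ is uniformly bounded on unit discs. Integrating \eqref{key} against a function whose Fourier transform is supported in $D$, and using the hypothesis, we obtain
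\begin{equation}\label{dens}
\int\phi\,d\sigma_\xi=\|\xi\|^2\int\phi\qquad\text{if }\hat\phi\in C_c^\infty(D).
\end{equation}

The measure $\sigma=\sigma_{\xi_0}$ is even and equals $\delta_0$ in $D$. For $\xi=\xi_0$, the right-hand side of \eqref{key} is $\la\Xi_0,\tau_a\Xi_0\ra=\widehat{G\sigma}(a)$. So $G*\sigma=G*\hat\sigma$, that is, $\hat\sigma=\sigma$. Theorem \ref{cert} now gives
$$\int_{k\ne0}G^t\,d\sigma\ge\int\hat F_t\,d\sigma-F_t(0)\ge\hat F_t(0)-F_t(0)\ge6e^{-\pi tr_0^2}.$$
Multiplying by $e^{\pi tr_0^2}$ and letting $t\to\infty$, we get
\begin{equation}\label{six}
\sigma(\partial D)\ge6.
\end{equation}

\noindent\emph{Step 2: an exclusion rule.}
For a bounded Borel set $F$, we define $Y_F:\mathcal H_0\to\mathcal V$ and $Q(F)$ by
$$Y_F\eta=\mathsf P\bigl(\xi_0\,G^{-1/2}(\Sigma)\Sigma(F)\eta\bigr),\qquad Q(F)=Y_FY_F^*.$$
Then $Q$ is a measure with values in nonnegative operators, and $\la\xi,Q(F)\xi\ra=\sigma_\xi(F)$. We claim that
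\begin{equation}\label{excl}
Y_F^*Y_{F'}=\Sigma(F\cap F'),\qquad Q(F)Q(F')=Q(F\cap F')\qquad\text{if }F'-F\subset D.
\end{equation}
By inner regularity we may take $F$ and $F'$ compact. Put $\tilde\eta=G^{-1/2}(\Sigma)\Sigma(F)\eta$, and define $\tilde\eta'$ in the same way from $F'$ and $\eta'$. Then
$$\la Y_F\eta,Y_{F'}\eta'\ra=\int G(a)^{1/2}\,\E\Bigl(\overline{u(0)}u(a)\ \overline{\tilde\eta}\,\tau_a\tilde\eta'\Bigr)da.$$
By Step 1 and the hypothesis, the bounded variable $\overline{u(0)}u(a)-G(a)^{1/2}$ has no spectrum in $D$. The field of the integrable variable $\overline{\tilde\eta}\,\tau_a\tilde\eta'$ has its spectrum in the compact set $F'-F\subset D$. By stationarity, the product of these two variables has expectation zero. The integral therefore equals
$$\int G(a)\la\tilde\eta,\tau_a\tilde\eta'\ra\,da=\la\Sigma(F)\eta,\Sigma(F')\eta'\ra,$$
which proves \eqref{excl}.

A half-open arc of $\partial D$ of angle $\pi/3$ satisfies the condition in \eqref{excl} with itself, so the corresponding operator $Q$ is a projection. Six such arcs partition $\partial D$, and \eqref{six} forces each of these projections to fix $\xi_0$. Subtracting this identity for two overlapping arcs, we find
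\begin{equation}\label{rot}
Q(J)\xi_0=Q(J_j)\xi_0,\qquad J_j=e^{ij\pi/3}J,\quad j\in\mathbb Z,
\end{equation}
for every half-open arc $J$ of angle less than $\pi/3$.

\smallskip\noindent\emph{Step 3: $\sigma$ has an atom on $\partial D$.}
Let $J$ have angle at most $\pi/18$, and let $\xi=Q(J)\xi_0$. Then
$$\|\xi\|^2=\sigma(J),\qquad\sigma_\xi(\{0\})=|\la\xi_0,\xi\ra|^2=\sigma(J)^2.$$
Put $r_1=\frac85r_0$, so that $r_1<2r_0\cos35^\circ$. A point $k$ with $0<|k|<r_1$ makes an angle of at most $35^\circ$ with all the points of some $J_j$. It is therefore at distance less than $r_0$ from each of them. By \eqref{excl} and \eqref{rot}, $\sigma_\xi$ vanishes on $\{0<|k|<r_1\}\setminus\partial D$.

We use a test function of a type familiar from packing bounds \cite{CE}. The second radial Dirichlet eigenvalue of the disc $\frac12D$ is $(2j_{0,2}/r_0)^2$, where $j_{0,2}=5.52\dots$ is the second zero of the Bessel function of order $0$. Since $j_{0,2}<\pi r_0r_1=5.80\dots$, there is a two-dimensional space of real radial functions $\psi$ with $\hat\psi\in C_c^\infty(\frac12D)$ on which $\int(r_1^2-|k|^2)\psi^2$ is positive definite. Choose $\psi\ne0$ in this space with $\psi=0$ on $\partial D$, and set $\phi=(r_1^2-|k|^2)\psi^2$. By \eqref{dens},
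$$\sigma(J)\int\phi=\int\phi\,d\sigma_\xi\le\phi(0)\,\sigma(J)^2.$$
So $\sigma(J)$ is either zero or larger than a fixed positive constant. By bisection, $\sigma$ has an atom $k_0\in\partial D$.

\smallskip\noindent\emph{Step 4: periodicity.}
Let $k_j=e^{ij\pi/3}k_0$ and $\eta_j=Y_{\{k_j\}}^*\xi_0$. Shrinking $J$ to $\{k_0\}$ in \eqref{rot} shows that $Y_{\{k_j\}}\eta_j$ is nonzero and independent of $j$. We have $\tau_x\eta_j=e_{k_j}(x)\eta_j$, so $|\eta_j|$ is constant by ergodicity. By \eqref{excl}, this constant is $\|Y_{\{k_j\}}\eta_j\|$, which does not depend on $j$. On the other hand, \eqref{weyl} gives $Y_{\{k_j\}}\eta_j=\eta_j\,u(-k_j)$.

Thus $|u(-k_j)|$ is almost surely independent of $j$. By stationarity and continuity, $|u|$ is almost surely periodic under the vectors $k_j-k_{j'}$, which generate a rotated copy of $\LL$. The hypothesis gives $\av|u|^2=1$.
\end{proof}

\section{Lower bound for the energy}
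In this section we assume \eqref{regime}, and $\Psi=\Psi_N$ is a sequence of normalized $N$-particle states such that
\begin{equation}\label{low}
\la\Psi,\KK\Psi\ra\le CN.
\end{equation}
Then $\la\Psi,\II\Psi\ra\le C\nu N$, because $V\ge0$, and both integrals in \eqref{SOS} are $O(N)$.

\subsection{The Husimi measure}
We write $\E_\Psi$ for the expectation under the Husimi measure. In $L^2(\mathfrak m)$, states are polynomials in the $\bar\zeta_j$, and $\dG(M)$ acts as $\partial_M=\sum M_{jk}\bar\zeta_j\,\partial/\partial\bar\zeta_k$. For $M$ of trace class, put $\beta_M=\la u,Mu\ra-\Tr M$. Gaussian integration by parts gives, for two $N$-particle vectors $\Phi,\Phi'$,
\begin{equation}\label{ibp}
\int F\,\overline{\Phi'}\,\dG(M)\Phi\,d\mathfrak m=\int(F\beta_M-\partial_MF)\,\overline{\Phi'}\,\Phi\,d\mathfrak m.
\end{equation}
We use this for $F=1$, for $F=\beta_M$, and for smooth compactly supported functions $F$ of finitely many values $u(x_j)$. In each case it follows from the finite-dimensional formula by approximation, since polynomials of fixed degree have all their Gaussian moments. Note that
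\begin{equation}\label{der}
\partial_Mu(x)=0,\qquad\bigl|\partial_M\overline{u(x)}\bigr|=|M^*u(x)|\le\|M^*u\|.
\end{equation}
For $M$ self-adjoint and $c\in\R$, the first two choices of $F$ give
\begin{equation}\label{mom}
\E_\Psi\beta_M=\la\Psi,\dG(M)\Psi\ra,\qquad\E_\Psi(\beta_M-c)^2=\|(\dG(M)-c)\Psi\|^2+\E_\Psi\|Mu\|^2.
\end{equation}
Let $\varrho$ and $\varrho_2$ be the one-body density and the diagonal two-body density of $\Psi$, with $\int\varrho=N$ and $\int\varrho_2=2\la\Psi,\II\Psi\ra$. Applying \eqref{mom} to the projection on $\Pi_0(\cdot,x)$, we get
$$\E_\Psi|u(x)|^2=\varrho(x)+1,\qquad\E_\Psi|u(x)|^4=\varrho_2(x)+4\varrho(x)+2.$$
Since $\|M_fu\|\le\|fu\|$, it follows that, for all $x\in\R^2$ and $f\in\mathscr S(\R^2)$,
\begin{equation}\label{apriori}
\int_\Omega\E_\Psi|u(x+y)|^4dy\le C\nu N,\qquad\int_\Omega\E_\Psi\|M_{f^y}u\|^2dy\le C_fN.
\end{equation}

\subsection{The local limit}
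Fix $0<\delta<1$ and let $\Omega_\delta=\{n\ge\delta\nu\}$, so that $\int_{\Omega_\delta}n=(1-\delta^2)N$. Let $\PP_N$ be the law of
$$u_y=n(y)^{-1/2}T_{-y}u,$$
where $u$ follows the Husimi measure and $y\in\Omega_\delta$ is independent, with density proportional to $n$.

\begin{pro}\label{local}
The sequence $\PP_N$ is tight on $\mathscr E$, and each of its limit points is carried by $\Ab$.
\end{pro}
\begin{proof}
By \eqref{apriori},
\begin{equation}\label{L4}
\sup_N\sup_x\int|v(x)|^4\,d\PP_N(v)<\infty.
\end{equation}
Tightness follows from Montel's theorem. Let $\PP$ be a limit point. It inherits \eqref{L4}, so $|v|^2$ is almost surely tempered.

The Husimi measure is invariant under phases. Up to a phase, $T_{-a}u_y$ equals $(n(y+a)/n(y))^{1/2}u_{y+a}$. Since $R_2\to\infty$, this ratio tends to $1$ uniformly on $\Omega_\delta$, and the law of $y+a$ differs from that of $y$ by $o(1)$ in total variation. Hence $\PP$ is stationary.

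Let $f$ be real, with $\hat f\in C_c^\infty(D\setminus\{0\})$. Then $\int f=0$ and $|\hat f|^2G\le CW_s$. By \eqref{mom}, \eqref{planch}, \eqref{SOS} and \eqref{apriori},
$$\int\Bigl(\int f|v|^2\Bigr)^2d\PP_N\le\frac C{\nu N}\int_{\Omega_\delta}\Bigl(\|X(f^y)\Psi\|^2+\E_\Psi\|M_{f^y}u\|^2\Bigr)dy\le\frac C\nu.$$
In the same way, the second integral in \eqref{SOS} gives $\int(\int\chi|v|^2-1)^2d\PP_N\le C/\nu$. The bound \eqref{L4} controls the tails in $x$, so we may pass to the limit.

Thus, $\PP$-almost surely, the Fourier transform of $|v|^2$ vanishes in $D\setminus\{0\}$. By stationarity we also have $\chi*|v|^2=1$ everywhere, so this transform equals $\delta_0$ near the origin. Proposition \ref{rigid} applies.
\end{proof}

\subsection{The uncertainty principle}
\begin{pro}\label{unc}
Under \eqref{low}, every continuous, integrable, radial function $U\ge0$ satisfies
$$\liminf\int U\,S_\Psi\ge Z[U].$$
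\end{pro}
\begin{proof}
The function $U$ is a pointwise limit of functions $w^2\le U$, with $w\in C_c^\infty$ real and radial. By \eqref{Z} and Fatou's lemma, it is enough to treat $U=w^2$. We pass to a subsequence which realizes the lower limit and along which $\PP_N\to\PP$.

Fix $\ell$ and $m$, and use the notation of \eqref{Cij}. For $y\in\Omega_\delta$, put $M_i=M_{f_i^y}$ and $X_i=\dG(M_i)$. Since $X_i=\int\theta_i(x)X(f^{x+y})\,dx$, Bessel's inequality and \eqref{planch} give
\begin{equation}\label{bessel}
\int_{\Omega_\delta}\sum_{i\le m}\|X_i\Psi\|^2dy\le|D_\ell|\,N\int w^2S_\Psi.
\end{equation}

Let $\Theta(v)$ be a smooth compactly supported function of finitely many values of $v$. Assume that its values are Hermitian antisymmetric $m\times m$ matrices of norm at most $1$. We evaluate it at $v=u_y$. The pointwise bound on its norm gives
$$\sum_i\|X_i\Psi\|^2\ge\sum_{i,j}\int\Theta_{ij}\,\overline{X_i\Psi}\,X_j\Psi\,d\mathfrak m.$$
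Let $d_y^2=n(y)^{-1}\sum_i\E_\Psi\|M_iu\|^2$. By \eqref{ibp}, its complex conjugate, and \eqref{der}, both
$$\int\Theta_{ij}\,\overline{X_i\Psi}\,X_j\Psi\,d\mathfrak m\qquad\text{and}\qquad\int\Theta_{ij}\,\overline\Psi\,X_iX_j\Psi\,d\mathfrak m$$
are equal to $\int\Theta_{ij}\beta_{M_i}\overline\Psi X_j\Psi\,d\mathfrak m+O(d_y\|X_j\Psi\|)$. Since $\Theta$ is antisymmetric,
$$\sum_{i,j}\Theta_{ij}X_iX_j=\frac12\sum_{i,j}\Theta_{ij}\,\dG([M_i,M_j]).$$
We apply \eqref{ibp} once more. The commutator has trace zero, and
$$\la u,[M_i,M_j]u\ra=n(y)\,C_{ij}(u_y),\qquad\|[M_i,M_j]u\|\le C(\|M_iu\|+\|M_ju\|).$$
Altogether, for every $\eta>0$,
$$(1+\eta)\sum_i\|X_i\Psi\|^2\ge\frac{n(y)}2\,\E_\Psi\sum_{i,j}\Theta_{ij}(u_y)C_{ij}(u_y)-C_\eta(1+d_y^2).$$

By \eqref{apriori}, the integral of $1+d_y^2$ over $\Omega_\delta$ is $O(N/\nu)$. By \eqref{L4}, $C_{ij}$ is approximated in $L^2(\PP_N)$, uniformly in $N$, by the continuous functions obtained by truncating the integral in \eqref{Cij}. It is also bounded in $L^2(\PP_N)$. We may therefore integrate in $y$, use \eqref{bessel} and pass to the limit. Letting then $\eta\to0$, we find
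$$|D_\ell|\liminf\int w^2S_\Psi\ge\frac{1-\delta^2}2\int\sum_{i,j}\Theta_{ij}(v)C_{ij}(v)\,d\PP(v).$$

The admissible matrices form a compact convex set containing $0$. Hence the functions $\Theta$ considered above are dense, in $L^2(\PP)$, among all measurable functions with values in this set. The choice $\Theta=-\operatorname{sign}C(v)$ belongs to it and gives $\sum\Theta_{ij}C_{ij}=\Tr|C(v)|$. Consequently
$$\liminf\int w^2S_\Psi\ge\frac{1-\delta^2}2\int|D_\ell|^{-1}\Tr|C(v)|\,d\PP(v).$$
We let $m\to\infty$ and then $\ell\to\infty$. By Proposition \ref{local}, Lemma \ref{trace} and Fatou's lemma, the left-hand side is at least $(1-\delta^2)Z[w^2]$. Finally, $\delta$ is arbitrary.
\end{proof}

\section{Upper bound for the energy}
\subsection{The classical field}
Fix $v\in\Ab$ with lattice $\LL$. We use the test function of \cite{ABN,ABL}, namely $u_0=\Pi_0(pv)$ with $p=\sqrt n$, but we need a more precise estimate of its energy. We write
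$$\mathcal F(u)=\int\tfrac12|u|^4-bn_0|u|^2,\qquad\lambda=\nu/R_2.$$
The function $n$ is $2\lambda$-Lipschitz.

\begin{lem}\label{class}
As $R_2\to\infty$, we have $\|u_0\|^2=N(1+O(1/R_2))$ and
\begin{equation}\label{pointw}
\bigl|u_0^2-nv^2\bigr|\le C\lambda\,e^{-\dist(x,\Omega)^2}.
\end{equation}
For $|t|\le1/2$, the function $u=\sqrt{1+t}\,u_0$ satisfies
\begin{equation}\label{Fu}
\mathcal F(u)+\frac b2\int n^2=O\bigl(\nu N(t^2+R_2^{-2})\bigr).
\end{equation}
\end{lem}
\begin{proof}
We write $u_0=pv+r$, with $r(x)=\int\Pi_0(x,y)(p(y)-p(x))v(y)\,dy$. Both $(p(y)-p(x))^2$ and $p(x)|p(y)-p(x)|$ are at most $|n(y)-n(x)|$. Hence
$$|r|^2+p|r|\le C\lambda\,e^{-\dist(x,\Omega)^2},$$
which gives \eqref{pointw}.

A bounded periodic function $h$ with mean zero is the Laplacian of a periodic $C^1$ function. Since $n^2\in W^{2,\infty}$ and $|\nabla^2n^2|\le C\lambda^2$, integration by parts gives
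\begin{equation}\label{osc}
\Bigl|\int nh\Bigr|\le C\lambda|\Omega|,\qquad\Bigl|\int n^2h\Bigr|\le C\lambda^2|\Omega|.
\end{equation}
With \eqref{pointw} and \eqref{AB}, this shows that $\|u_0\|^2=N$ and $\int|u_0|^4=b\int n^2$, up to relative errors $O(1/R_2)$.

We now expand $\mathcal F(pv+r)$ in powers of $r$. By \eqref{osc}, the term of order zero is $-\frac b2\int n^2+O(\lambda^2|\Omega|)$. The terms of order at least two are $O(\lambda^2|\Omega|)$, because $|n_0|\le C\lambda(1+\dist(x,\Omega))^2$ outside $\Omega$. The linear term is $2\re\int p^3\bar hr$, where $h=(|v|^2-b)v$. We use the elementary inequality
$$\bigl|4p(x)^3(p(y)-p(x))-n(y)^2+n(x)^2\bigr|\le3\,(n(y)-n(x))^2,$$
whose two sides vanish unless $x$ or $y$ lies in $\Omega$. It gives
$$4\int p^3\bar hr=\int n^2\,\overline{\Pi_0h}\,v-\int n^2\bar hv+O(\lambda^2|\Omega|).$$
By \eqref{AB}, $\Pi_0h=0$ and $\av(\bar hv)=0$. So the linear term is also $O(\lambda^2|\Omega|)$.

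Since $\lambda^2|\Omega|=2\nu N/R_2^2$, this proves \eqref{Fu} for $t=0$. The general case follows from the identity $\mathcal F(u)=(1+t)\mathcal F(u_0)+\frac12t(1+t)\int|u_0|^4$.
\end{proof}

\subsection{The quantum fluctuations}
Fix $\delta>0$. On $\{q\in\BB:\omega(q)>\delta\}$ we set
$$\gamma(q)=\frac12\Bigl(\frac{A(q)}{\omega(q)}-1\Bigr),\qquad\alpha(q)=-\frac{\overline{B(q)}}{2\omega(q)},$$
and we set $\gamma=\alpha=0$ elsewhere. These functions are bounded and even, and $|\alpha|^2=\gamma(1+\gamma)$. We have
$$c_\delta:=-\int_\BB\bigl(A\gamma+\re(B\alpha)\bigr)=\frac12\int_{\BB\cap\{\omega>\delta\}}(A-\omega).$$
The function $\omega^2$ is real-analytic and not identically zero (see the appendix). So $\omega>0$ almost everywhere, and $c_\delta\to c_*$ as $\delta\to0$.

By the isometry of Section 3.1, the kernels
$$\gamma_0(x,x')=\int_\BB\gamma(q)\,v_q(x)\overline{v_q(x')}\,dq,\qquad\alpha_0(x,x')=\int_\BB\alpha(q)\,v_q(x)v_{-q}(x')\,dq$$
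define bounded operators. The kernel $\alpha_0$ is symmetric, and
$$\begin{pmatrix}\gamma_0&\alpha_0\\ \alpha_0^*&1+\bar\gamma_0\end{pmatrix}\ge0.$$
Let $K=M_{1_\Omega}$, so that $0\le K\le1$ and $\Tr K=|\Omega|$. The pair $\gamma_1=K\gamma_0K$, $\alpha_1=K\alpha_0K^T$ satisfies the same matrix inequality, and $\Tr\gamma_1\le C|\Omega|$. Such a pair is the covariance of a quasi-free state on Fock space (see for instance \cite{Na}). We displace this state by the field $u=\sqrt{1+t}\,u_0$, and denote expectations in the resulting state by $\la\cdot\ra$.

\begin{pro}\label{trial}
Assume \eqref{regime} and $t=O(1/\nu+1/R_2)$. Then $\la\KK\ra=-c_\delta N+o(N)$. Moreover, for a self-adjoint one-body operator $M$,
\begin{equation}\label{var}
\la\dG(M)^2\ra-\la\dG(M)\ra^2\le C_\delta\bigl(\|Mu\|^2+\|MK\|_{HS}^2\bigr).
\end{equation}
\end{pro}
\begin{proof}
The bound \eqref{var} follows from Wick's rule and the boundedness of $\gamma_0$ and $\alpha_0$. With the kernels evaluated on the diagonal, Wick's rule also gives
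$$\la\KK\ra=\mathcal F(u)+\frac b2\int n^2+\int\Bigl((2|u|^2-bn_0)\gamma_1+\re(\bar u^2\alpha_1)+\gamma_1^2+\tfrac12|\alpha_1|^2\Bigr)dx.$$
By \eqref{Fu}, the first two terms add up to $O(N/\nu+N\nu/R_2^2)=o(N)$.

The unit vector $\varphi_x=\Pi_0(\cdot,x)$ satisfies $\|K\varphi_x-1_\Omega(x)\varphi_x\|\le e^{-\dist(x,\partial\Omega)^2}$. On the diagonal, $\gamma_1$ and $\alpha_1$ therefore differ from $1_\Omega\gamma_0$ and $1_\Omega\alpha_0$ by $O(e^{-\dist(x,\partial\Omega)^2})$. Replacing them costs $O(\nu R_1)=O(N/R_2)$. The last two terms of the integral are $O(|\Omega|)$. By \eqref{pointw}, we are left with
$$\la\KK\ra=\int n\,\Bigl((2|v|^2-b)\gamma_0+\re(\bar v^2\alpha_0)\Bigr)dx+o(N).$$
The bracket is bounded and periodic, and its mean is $-c_\delta$ by \eqref{AB}. We conclude with \eqref{osc}.
\end{proof}

\section{Proof of the theorems}
\subsection{Proof of Theorem \ref{th1}}
\emph{Step 1: upper bound.} Fix a small $\delta$ and a large number $m$. We choose $t$ so that
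$$\la\NN\ra=(1+t)\|u_0\|^2+\Tr\gamma_1=N+m\sqrt N.$$
Since $\Tr\gamma_1=O(N/\nu)$ and $N\ge\nu R_2^2$, we have $t=O(1/\nu+1/R_2)$. Let $P$ be the spectral projection on $\{N\le\NN\le N+2m\sqrt N\}$. By \eqref{var} and Chebyshev's inequality, $\la1-P\ra\le C_\delta/m^2$, and hence $\la\NN(1-P)\ra\le C_\delta N/m$.

The operator $\KK$ commutes with $P$, and $\KK\ge-\NN$. Therefore
\begin{equation}\label{sector}
\la\KK P\ra\le-c_\delta N+C_\delta N/m+o(N).
\end{equation}
The right-hand side is negative. It thus bounds the energy $\KK$ of some normalized state with $N'$ particles, where $N\le N'\le N+2m\sqrt N$.

Tracing out $N'-N$ particles does not increase $H$, whose terms are nonnegative. It therefore increases $\KK$ by at most $2bm\nu\sqrt N$. This is $o(N)$, because $\nu^2/N\le\nu/R_2^2\to0$. Letting $m\to\infty$ and then $\delta\to0$, we obtain the upper bound in \eqref{goal}.

\smallskip\noindent\emph{Step 2: lower bound.} By Step 1, ground states satisfy \eqref{low}. Propositions \ref{sos} and \ref{unc} give
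$$\liminf\frac{\la\Psi,\KK\Psi\ra}N\ge\frac12Z[W_s]-\frac{2-b}2.$$
As $s\to\infty$, we have $Z[W_s]\to Z[W]$ by dominated convergence. By \eqref{ZW}, this proves \eqref{goal}.

\smallskip\noindent\emph{Step 3: comparison with $I(\ep,\kappa)$.} Let $I_0=\frac23(bg_0\ep\kappa/\pi)^{1/2}$. Lemma \ref{class}, with $t=O(1/R_2)$ chosen so that $\|u\|^2=N$, gives $I(\ep,\kappa)\le I_0+C\kappa^2$.

Conversely, product states give $I(\ep,\kappa)\ge E_{N'}/N'$ for every $N'$. Proposition \ref{sos}, applied with $N'$ in place of $N$, gives $E_{N'}/N'\ge I_0-C\kappa^2-g_0/N'$. We let $N'\to\infty$. Thus $N|I(\ep,\kappa)-I_0|\le CN\kappa^2\to0$.\qed

\subsection{Proof of Theorem \ref{th2}}
We take $R_1=R_2=R$ and $\nu=2N/(\pi R^2)$, and let $\mathcal M$ be the total angular momentum. Then
$$H=\II+\mu(\mathcal M+\NN),\qquad\mu=\frac{b\nu}{\pi R^2}.$$
As a function of $R$, the quantity $\frac23b\nu N-\mu L$ has the maximum $2bN^3/(9L)$, which is reached at $R_*^2=3L/(\pi N)$. The assumption on $L$ means that \eqref{regime} holds for $R_*/2\le R\le2R_*$, and then $\mu N=o(N)$. The lower bound follows from \eqref{goal} with $R=R_*$.

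For the upper bound, we first observe that
\begin{equation}\label{mono}
\Upsilon_N(L)\le\Upsilon_{N'}(L')\qquad\text{if }N'\ge N\text{ and }L'\le L.
\end{equation}
Indeed, tracing out particles increases neither $\II$ nor $\mathcal M$. Multiplication by $\sum z_j$ commutes with $\II$ and raises $\mathcal M$ by one.

In the trial state of Step 1, $\la\mathcal M\ra$ is a continuous function of $R$. By \eqref{pointw}, it equals $\frac\pi3NR^2(1+o(1))$, uniformly for $R_*/2\le R\le2R_*$. We can thus choose $R$ in this interval so that $\la\mathcal M\ra=L-mR_*^2\sqrt N$. By \eqref{var}, the variance of $\mathcal M$ is at most $C_\delta R_*^4N$.

Hence \eqref{sector} remains true if $P$ also imposes $L-2mR_*^2\sqrt N\le\mathcal M\le L$. In one of the corresponding sectors $(N',L')$, we get
$$\Upsilon_{N'}(L')\le\tfrac23b\nu N-\mu L-c_\delta N+C_\delta N/m+O(m\nu\sqrt N)+o(N).$$
We bound the first two terms by $2bN^3/(9L)$, use \eqref{mono}, and conclude as in Step 1.\qed

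\subsection{Proof of Theorem \ref{th3}}
By Theorem \ref{th1}, the states $\Psi$ satisfy \eqref{low}. Statement (i) follows from Proposition \ref{local}, because $y$ lies outside $\Omega_\delta$ with probability $\delta^2$.

For (ii), we may assume that $\phi$ is real. By \eqref{goal}, \eqref{SOS} and \eqref{ZW}, we have $\limsup\int W_sS_\Psi\le Z[W]$. For $s$ large and $|t|$ small, $W_s+t\phi\ge0$. We apply Proposition \ref{unc} to this function and let $s\to\infty$. This gives
$$\liminf\ t\int\phi\,S_\Psi\ge Z[W+t\phi]-Z[W].$$
Since $|\phi|\le CW$, monotonicity and homogeneity give $|\omega_{W+t\phi}-\omega|\le C|t|\,\omega$. We may thus differentiate \eqref{Z} under the integral at $t=0$. Writing $k=q+a$, we find
$$\frac d{dt}Z[W+t\phi]\Big|_{t=0}=\int\frac{\phi(k)}{\omega(k)}\sum_{a\in\LL}W(k+a)\bigl(1-\cos2\pi[k,a]\bigr)\,dk=\int\phi\,\frac{A-\re B}\omega.$$
Letting $t\to0^+$ and $t\to0^-$ proves (ii).\qed

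\section{Appendix: the size of $c_*$}
By Poisson's formula, $A(q)=2\sum_aG(a)e^{2i\pi[a,q]}-b$. Hence $\int_\BB A^2=4\sum_aG(a)^2-4b+b^2$. Unfolding one of the two sums in $|B|^2$ gives
$$\int_\BB|B|^2=\sum_{a\in\LL}\int_{\R^2}G(k)G(k+a)e^{-2i\pi[k,a]}\,dk=\frac12\sum_{a\in\LL}G(a)=\frac b2.$$
With $\sum_aG(a)^2=1.00423\dots$, we obtain $\int_\BB\omega^2=0.1434\dots$. The Cauchy-Schwarz inequality then gives $0<\int_\BB\omega<0.379$. Since $2-b=0.8404\dots$, it follows that $0.23<c_*<0.43$.

\end{document}
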